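\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zbar}{\overline{\mathbb Z}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\AH}{\operatorname{AH}}
\newcommand{\house}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}

\title[Liouville's constant and algebraic powers]
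{Algebraic Independence of Liouville's Constant and the
Gelfond--Schneider Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In 1930, Mahler showed that $e$ is algebraically independent of every
Liouville number. For $e^\pi$ and $2^{\sqrt2}$, the known transcendence
measures leave the corresponding question open even for Liouville's
constant $\ell=\sum_{n\geq1}10^{-n!}$. We settle this case: $\ell$ is
algebraically independent of every transcendental number
$\xi=e^{\beta_0}\alpha_1^{\beta_1}\cdots\alpha_r^{\beta_r}$ with
algebraic $\alpha_j$ and $\beta_j$. Quantitatively, the classical bound
for the exponent of one algebraic approximation to $\xi$ holds, up to
factors of lower order, for the product of the exponents of any fixed
number of consecutive approximations. The proof uses an interpolation
determinant at several heights and an exponential factor that nearly
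clears the denominators of the series $(1+t)^\beta$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We call a complex number $\xi$ a \emph{Baker number} if it is
transcendental and can be written as
\begin{equation}\label{eq:xi}
\xi=\exp(\beta_0+\beta_1\lambda_1+\cdots+\beta_r\lambda_r),
\end{equation}
where the numbers $\beta_j$ and $\alpha_j:=e^{\lambda_j}$ are algebraic;
see \cite[Chapter~2]{Baker}. The best known examples are the
Gelfond--Schneider numbers $e^\pi=(-1)^{-i}$ and $2^{\sqrt2}$. We compare
them with \emph{Liouville's constant}
\[
\ell:=\sum_{n\geq1}10^{-n!}.
\]

Mahler \cite{Mahler1930} proved that $e$ is algebraically independent of
every Liouville number. His work of 1932 \cite{Mahler1932} gives the same
conclusion for $\pi$ and $\log2$, and for any transcendental number that
is not a $U$-number in his classification. Whether $e^\pi$ and
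$2^{\sqrt2}$ are $U$-numbers, or even Liouville numbers, is a
long-standing problem; see \cite{Bugeaud,Waldschmidt2004} for background.
Write $h$ for the absolute logarithmic Weil height. For a Baker number
$\xi$ and algebraic numbers $\zeta$ of bounded degree and large height,
the theory of linear forms in logarithms gives
\begin{equation}\label{eq:classical}
\log|\xi-\zeta|\geq-C\,h(\zeta)\log h(\zeta);
\end{equation}
see \cite{Waldschmidt1978}, \cite[Chapter~9]{Waldschmidt2000}, and the
earlier work of Cijsouw \cite{Cijsouw}. Hence $\xi$ is algebraically
independent of $\sum10^{-u_n}$ when $u_{n+1}/(u_n\log u_n)$ is unbounded.
For $u_n=n!$ this quotient tends to zero. To our knowledge, even the
transcendence of $e^\pi+\ell$ and of $\ell^{\sqrt2}$ has remained open.

We resolve these questions by estimating several approximations at once.

\begin{theorem}\label{thm:chain}
Let $\xi$ be a Baker number, let $k\geq1$ be an integer, and let $B\geq1$.
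There are constants $c$ and $w_0\geq16$ for which the following holds.
Suppose that $w_0\leq w_1<\cdots<w_{k+1}$ are real numbers and that
$\zeta_1,\ldots,\zeta_k$ are algebraic numbers with
\[
\deg\zeta_i\leq B,\qquad h(\zeta_i)\leq Bw_i,\qquad
|\xi-\zeta_i|\leq Be^{-w_{i+1}}\qquad(1\leq i\leq k).
\]
Then
\begin{equation}\label{eq:chain}
w_{k+1}\leq w_1(\log w_1)(\log\log w_1)^c.
\end{equation}
\end{theorem}

For $k=1$ this is slightly weaker than \eqref{eq:classical}. The new cases
are $k\geq2$, where iterating \eqref{eq:classical} gives only
$w_{k+1}\ll w_1(\log w_1)^k$. As the power of $\log w_1$ in
\eqref{eq:chain} does not grow with $k$, we can treat series whose gaps
are much smaller than those of $\ell$.

\begin{corollary}\label{cor:field}
Let $\eps>0$, and let $(u_n)$ be an increasing sequence of positive
integers with $u_{n+1}\geq n^\eps u_n$ for all large $n$. Let $\mathbb K$
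be the field generated over $\Q$ by all the numbers
\[
\sum_{n\geq1}a_n\alpha^{u_n},
\]
where $(a_n)$ is a bounded sequence of integers and $\alpha$ is algebraic
with $0<|\alpha|<1$. Then every Baker number is transcendental over
$\mathbb K$.
\end{corollary}

The choice $u_n=n!$ gives the result of the title.

\begin{theorem}\label{thm:liouville}
Liouville's constant is algebraically independent of every Baker number,
in particular of $e^\pi$ and of $2^{\sqrt2}$. Moreover, $\ell^\beta$ is
transcendental for every nonzero algebraic number $\beta$.
\end{theorem}

Theorem~\ref{thm:chain} also restricts the expansions of Baker numbers.

\begin{corollary}\label{cor:digits}
Let $\xi$ be a positive real Baker number. Let $q_n$ be the denominator of
its $n$th convergent, and let $Z(n)$ be the number of nonzero digits among
its first $n$ digits in a fixed integer base. Then
\[
\frac{\log\log q_n}{n\log n}\longrightarrow0,
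\qquad
\frac{Z(n)\log\log n}{\log n}\longrightarrow\infty.
\]
\end{corollary}

Inequality \eqref{eq:classical} shows only that the first quotient is
bounded and that the second stays away from zero.

Our argument needs several approximations of comparable logarithmic
scale. It does not exclude isolated ones, and so it does not decide
whether $e^\pi$ is a Liouville number. Much more is now known for
logarithms. The irrationality exponent equals $2$ for $\pi$ \cite{OpenAI}
and for nonzero logarithms of positive rational numbers
\cite{Chudnovsky,LiuJiangZhang}; an extension to iterated integrals on
curves, attributed to OpenAI, is quoted in \cite[Section~4]{MeanGap}.
These results concern periods, and the numbers $e^\pi$ and $2^{\sqrt2}$
are not known to belong to the classes that they cover.

\medskip
\noindent
\textit{The correction mechanism.}
Suppose that we work to precision $e^{-V}$. When $\beta$ is irrational,
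the $s$th Taylor coefficient of $(1+t)^\beta$ has a denominator of
logarithmic size comparable to $s\log s$. One can therefore afford only
about $V/\log V$ derivatives at each interpolation point. This shortage of
equations accounts for the factor $\log h(\zeta)$ in \eqref{eq:classical}.
Several approximations provide additional unknowns, so they do not
directly make up for it.

We turn the shortage of equations into a shortage of unknowns. Given an
algebraic integer $\beta$ and a bound $P$, we find an algebraic integer
$\delta$, all of whose conjugates are $O(P)$, such that
\[
\delta^p\equiv\beta\pmod p\qquad\text{for every prime }p\leq P.
\]
Let $\varphi(t)$ be a short truncation of $(\delta-\beta)\log(1+t)$. These
congruences make the series $(1+t)^\beta e^{\varphi(t)}$ nearly integral at
the primes up to $P$. The degree of $\delta$ is not controlled, but this
costs nothing, since our estimates hold for all of its conjugates. The
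polynomial $\varphi$ is carried by an additive coordinate, whose degree
must stay below $V/\log V$. The unknowns lost in this way are recovered by
giving each $\zeta_i$ its own variable. The gain is essentially the
product of the ratios $w_{i+1}/w_i$.

Interpolation determinants are due to Laurent \cite{Laurent}. The use of
one variable for each approximation goes back to the method of Thue,
Siegel and Roth \cite{Roth}. We take from \cite{OpenAI} the idea of placing
these variables along a common analytic subgroup and expanding the
approximation errors transversally. An auxiliary additive factor appears,
for another purpose, in the work of Hirata-Kohno \cite{HirataKohno}. For
the treatment of denominators when the $\beta_j$ are rational, see Gaudron
\cite{Gaudron}. Our multiplicity estimate follows the methods of Philippon
\cite{Philippon}, W\"ustholz \cite{Wustholz} and Faltings \cite{Faltings}.
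The new ingredient is the correction of the binomial series. It uses the
Artin--Hasse exponential, in the spirit of Dwork's exponential
\cite[Chapter~7]{Robert}, at many primes simultaneously.

\section{Arithmetic preliminaries}\label{sec:prelim}

\noindent
\textbf{Notation and conventions.}
We regard $\Qbar$ as a subfield of $\C$ and write $\Zbar$ for its ring of
integers. For $\theta\in\Qbar$, let $\house\theta$ be the largest modulus
of a conjugate of $\theta$. The letter $p$ denotes a prime, and $v_p$ is
any extension to $\Qbar$ of the $p$-adic valuation, with $v_p(p)=1$. We
write $[t^s]g$ for the coefficient of $t^s$ in a series $g$, and $|s|$ for
the sum of the entries of a multi-index $s$. We use the estimates of
Mertens and Chebyshev in the forms
\[
\sum_{p\leq y}\frac{\log p}{p}=\log y+O(1),\qquad
\sum_{p\leq y}\frac{\log p}{p-1}=\log y+O(1),
\]
and $\log\lcm(1,\ldots,n)\ll n$.

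This section constructs the number $\delta$. The first lemma is a simple
statement of Fekete--Szeg\H o type; compare \cite{Cantor,FeketeSzego}. Its
constant is independent of the degree and of the discriminant.

\begin{lemma}[Approximation by an algebraic integer]\label{lem:round}
For every $\theta\in\Qbar$ there is $y\in\Zbar$ with
$\house{y-\theta}\leq3$.
\end{lemma}

\begin{proof}
Put $F=\Q(\theta)$. Rounding coordinates in an integral basis gives a
constant $C\geq1$ such that each $a\in F$ has a representative $a'$ modulo
$\mathcal O_F$ with $\house{a'}\leq C$. Choose an integer $J\geq1$ with
$C\leq(3/2)^J$ and an integer $q\geq1$ with $q\theta\in\mathcal O_F$, and
put $n=2q^JJ!$. For $1\leq j\leq J$, the integer
$\binom nj=\frac nj\binom{n-1}{j-1}$ is divisible by $q^J$. Thus the
coefficients of $Y^{n-1},\ldots,Y^{n-J}$ in $(Y-\theta)^n$ are integral.

We can now choose $b_{J+1},\ldots,b_n\in F$ successively, with
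$\house{b_j}\leq C$, so that
\[
(Y-\theta)^n+\sum_{j=J+1}^nb_j(Y-\theta)^{n-j}\in\mathcal O_F[Y].
\]
Indeed, $b_j$ adjusts the coefficient of $Y^{n-j}$ and leaves the higher
ones unchanged. Let $y$ be a root of this monic polynomial. Then
$y\in\Zbar$, and every conjugate $z$ of $y-\theta$ satisfies
$|z|^n\leq\sum_{j=1}^n(3/2)^j|z|^{n-j}$. This forces $|z|\leq3$.
\end{proof}

\begin{lemma}[A simultaneous $p$th root]\label{lem:delta}
Let $\beta\in\Zbar$ and $P\geq2$. There is $\delta\in\Zbar$ such that
\[
\delta^p\equiv\beta\pmod{p\Zbar}\quad(p\leq P),
\qquad \house\delta\ll P,
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
For each $p\leq P$, choose a $p$th root $b_p$ of $\beta$ and an integer
$e_p$ congruent to $1$ modulo $p$ and to $0$ modulo the other primes up to
$P$. Put
\[
\delta_0=\sum_{p\leq P}e_pb_p,\qquad \varpi=\prod_{p\leq P}p^{1/p}.
\]
Lemma~\ref{lem:round} gives $y\in\Zbar$ with
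$\house{y+\delta_0/\varpi}\leq3$. Set $\delta=\delta_0+\varpi y$. All
conjugates of $\varpi$ have modulus $\varpi$, so
$\house\delta\leq3\varpi\ll P$. For $p\leq P$, the $p$th power map is
additive modulo $p\Zbar$ and $\varpi^p\in p\Zbar$. Hence
$\delta^p\equiv b_p^p=\beta$.
\end{proof}

\section{Correction of the binomial series}\label{sec:correction}

In Section~\ref{sec:heights} we shall differentiate to an order $T$ only
slightly smaller than $V$, and take $P$ within a power of $\log T$ of $T$.
The next lemma then lowers the logarithmic cost of the denominators from
$O(\log T)$ to $O(\log\log T)$ for each derivative.

\begin{lemma}[Integral correction]\label{lem:correction}
Let $T$ be an integer and let $3\leq P\leq T$. Put
$n_0=\lceil\log T\rceil$. There is a product $\varrho$ of nonnegative
rational powers of primes, depending only on $P$ and $T$, such that
\begin{equation}\label{eq:rho}
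\log\varrho\leq\log(T/P)+\log\log T+O(1)
\end{equation}
and the following holds. For every $\beta\in\Zbar$ there is
$\varphi\in t\,\Qbar[t]$ for which
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $\lcm(1,\ldots,n_0)\,\varphi\in\Zbar[t]$;
\item every conjugate of $\varphi$ is $O_\beta(P)$ on the disc
$|t|\leq1/2$;
\item the series $g(t)=(1+t)^\beta e^{\varphi(t)}$ satisfies
$\varrho^s[t^s]g\in\Zbar$ for $0\leq s<T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varrho=\prod_{p\leq T}p^{c_p}$, where
\[
c_p=\frac3{n_0p}\quad\text{if }n_0<p\leq P,
\qquad
c_p=\frac1{p-1}\quad\text{otherwise}.
\]
The primes in $(n_0,P]$ contribute $O(1)$ to $\log\varrho$, and
\eqref{eq:rho} follows from Mertens' estimate. Take $\delta$ from
Lemma~\ref{lem:delta} and define
\[
\varphi(t)=(\delta-\beta)\sum_{n=1}^{n_0}\frac{(-1)^{n-1}}nt^n.
\]
Assertions (i) and (ii) are clear, and
\begin{equation}\label{eq:logg}
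\log g(t)=\delta\sum_{n\leq n_0}\frac{(-1)^{n-1}}nt^n
+\beta\sum_{n>n_0}\frac{(-1)^{n-1}}nt^n.
\end{equation}

We check (iii) at each valuation $v_p$. Since $v_p(j!)\leq j/(p-1)$, the
exponential of a series without constant term is integral at $v_p$
whenever all coefficients of that series have valuation at least
$1/(p-1)$.

If $p>T$, then neither \eqref{eq:logg} nor the exponential series involves
a denominator divisible by $p$ modulo $t^T$. If $p\leq T$ and
$p\notin(n_0,P]$, then the coefficient of $t^n$ in $\log g(\varrho t)$ has
valuation at least
\[
\frac n{p-1}-v_p(n)\geq\frac1{p-1}.
\]
In both cases (iii) holds at $v_p$.

Suppose finally that $n_0<p\leq P$. Then $p$ is odd. The Artin--Hasse
series
\[
\AH(u)=\exp\Bigl(\sum_{j\geq0}\frac{u^{p^j}}{p^j}\Bigr)
\]
has $p$-integral rational coefficients \cite[Chapter~7]{Robert}. The same
is true of $\AH(u)^{\pm1/n}$ when $p\nmid n$. Define
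$R(t)=\sum_mR_mt^m$, with $R(0)=0$, by
\[
g(t)=e^{R(t)}\prod_{n=1}^{n_0}\AH(\delta t^n)^{(-1)^{n-1}/n}.
\]
The product is integral at $v_p$. By \eqref{eq:logg}, we have $R_m=0$ for
$m\leq n_0$ and $mR_m\in\Zbar$ for all $m$. It suffices to prove that
\begin{equation}\label{eq:Rm}
v_p(R_m)+\frac{3m}{n_0p}\geq\frac1{p-1}\qquad(m>n_0).
\end{equation}

Let $n_0<m\leq n_0p$. If $p\nmid m$, then $v_p(R_m)\geq0$. If $m=np$, then
$n\leq n_0<p$ and $m\equiv n\pmod2$, so that
\[
R_m=(-1)^{n-1}\frac{\beta-\delta^p}{np}.
\]
Again $v_p(R_m)\geq0$, by the choice of $\delta$. The left side of
\eqref{eq:Rm} is thus at least $3/p\geq1/(p-1)$.

If $m=yn_0p$ with $y>1$, then
$v_p(m)\leq2+\log y/\log p\leq1+y$. The left side of \eqref{eq:Rm} is
therefore at least $2y-1>1$.
\end{proof}

\section{A multiplicity estimate with separated degrees}\label{sec:zero}

Fix $r\geq0$, $k\geq1$, and complex numbers $\beta_1,\ldots,\beta_r$ such
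that $1,\beta_1,\ldots,\beta_r$ are linearly independent over $\Q$. Put
$m=r+k+1$ and
\[
G=\C\times(\C^*)^r\times(\C^*)^k,
\]
with coordinates $x,Y_1,\ldots,Y_r,X_1,\ldots,X_k$. We use the commuting
invariant vector fields
\[
E_i=X_i\frac{\partial}{\partial X_i},\qquad
\partial_0=\frac{\partial}{\partial x}+\sum_{i=1}^kE_i,\qquad
\partial_j=Y_j\frac{\partial}{\partial Y_j}+\beta_j\sum_{i=1}^kE_i,
\]
where $1\leq i\leq k$ and $1\leq j\leq r$. None of them increases a partial
degree of a polynomial. The dual basis of differential forms is
\[
\theta_i=\frac{dX_i}{X_i}-dx-\sum_{j=1}^r\beta_j\frac{dY_j}{Y_j},\qquad
\omega_0=dx,\qquad \omega_j=\frac{dY_j}{Y_j}.
\]

\subsection{Lengths along a component}

Let $Z\subset G$ be an irreducible subvariety of codimension $c\geq1$, with
prime ideal $\fp\subset\C[G]$. Its \emph{conormal space} $\cN(Z)$ is the
$c$-dimensional vector space over $\C(Z)$ spanned by the differentials of
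the elements of $\fp$, with coefficients restricted to $Z$. We say that
$c$ vector fields are \emph{transverse} to $Z$ if they induce a basis of
the dual of $\cN(Z)$. If $Z$ is a component of the zero set of an ideal
$I$, let $\len(I,Z)$ be the length of $\C[G]_\fp/I\C[G]_\fp$.

The two bounds below are standard; compare \cite{Philippon,Wustholz}. For
the first one we use the multihomogeneous B\'ezout inequality
\cite[Chapter~12]{Fulton}: over an algebraically closed field, $c$
polynomials in $c$ variables, each of degree at most $d_j$ in the $j$th
variable, have at most $c!\,d_1\cdots d_c$ isolated common zeros, counted
with multiplicity.

\begin{lemma}\label{lem:length}
Write $z_1,\ldots,z_m$ for the coordinates on $G$. Let $I$ be generated by
polynomials of degree at most $d_j$ in $z_j$, and let $Z$ be a component of
its zero set, of codimension $c\geq1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
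\item If the fields $\partial/\partial z_j$, $j\in J$, are transverse to
$Z$, then
\[
\len(I,Z)\leq c!\prod_{j\in J}d_j.
\]
The sum of $\len(I,Z)$ over all components $Z$ of dimension zero is at most
$m!\,d_1\cdots d_m$.
\item Let $\Delta_1,\ldots,\Delta_c$ be commuting vector fields transverse
to $Z$, and let $\tau_1,\ldots,\tau_c$ be positive integers. If
$\Delta^aI\subset\fp$ whenever $0\leq a_j<\tau_j$ for all $j$, then
$\len(I,Z)\geq\tau_1\cdots\tau_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), transversality implies that the $z_j$ with $j\notin J$ form a
transcendence basis of $\C(Z)$. Over the field $\Bbbk$ that they generate,
$\fp$ becomes a maximal ideal in the remaining $c$ variables. The length is
at most the dimension of the local quotient over $\Bbbk$, and hence at most
the sum of the lengths of $I$ at its isolated zeros over
$\overline\Bbbk$. These zeros remain isolated, and their lengths do not
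decrease, when $I$ is replaced by the ideal of $c$ general linear
combinations of its generators. B\'ezout's inequality gives the first
assertion. The same argument with $\Bbbk=\C$ gives the second.

For (ii), work in $\C[G]_\fp$ and choose $f_1,\ldots,f_c$ in its maximal
ideal $\fp$ with $\Delta_if_j\equiv1$ for $i=j$ and $\Delta_if_j\equiv0$
for $i\neq j$, modulo $\fp$. List the multi-indices $a$ with $a_j<\tau_j$
so that $|a|$ is nondecreasing. Let $J_n$ consist of the $f$ such that
$\Delta^af\in\fp$ for the first $n$ of them. By Leibniz' rule, each $J_n$
is an ideal, and it contains $I$. If $a$ is the $n$th multi-index, then
$f_1^{a_1}\cdots f_c^{a_c}$ lies in $J_{n-1}$ but not in $J_n$. These
ideals therefore form a strictly decreasing chain of length
$\tau_1\cdots\tau_c$.
\end{proof}

The hypothesis on the $\beta_j$ enters through the next observation.

\begin{lemma}\label{lem:residue}
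If $\theta_i\in\cN(Z)$ for some $i$, then $x,Y_1,\ldots,Y_r$ are constant
on $Z$.
\end{lemma}

\begin{proof}
Otherwise one of them is nonconstant on an irreducible curve in $Z$ that
meets the smooth locus of $Z$. The form $\theta_i$ vanishes on this curve.
Taking residues on its smooth complete model gives
$\ord X_i=\sum_j\beta_j\ord Y_j$ at every point. By linear independence,
all these orders are zero. Thus $X_i$ and the $Y_j$ are constant on the
curve, and then $dx=0$ on it as well. This is a contradiction.
\end{proof}

\subsection{The estimate}

Let $N,L,T,K$ and $D_i,M_i$ $(1\leq i\leq k)$ be positive integers, and put
\begin{equation}\label{eq:S}
S=\frac{T^{r+1}M_1\cdots M_k}{NL^rD_1\cdots D_k}.
\end{equation}
Up to a constant, $S$ is the number of conditions imposed below at one
point, divided by the number of available monomials.

\begin{lemma}[Multiplicity estimate]\label{lem:zero}
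There is a constant $C_0$, depending only on $r$ and $k$, with the
following property. Assume that
\begin{enumerate}[label=\textup{(Z\arabic*)},leftmargin=3em]
\item $T\geq C_0\max\{N,L,D_1\cdots D_k\}$;
\item $M_i\geq C_0D_j$ whenever $i<j$;
\item $D_i\geq M_i$ and $SD_i/M_i\geq C_0$ for all $i$;
\item $KS\geq C_0$.
\end{enumerate}
Let $f$ be a polynomial with $\deg_xf<N$, $\deg_{Y_j}f<L$ and
$\deg_{X_i}f<D_i$. If the derivatives
\[
\partial_0^{s_0}\cdots\partial_r^{s_r}E_1^{\kappa_1}\cdots E_k^{\kappa_k}f
\qquad(s_0+\cdots+s_r<T,\quad 0\leq\kappa_i<M_i)
\]
all vanish at $K$ distinct points of $G$, then $f=0$.
\end{lemma}

\begin{proof}
Put $C_1=m!\,m^{2m}$ and $C_0=2C_1$, and suppose that $f\neq0$. Set
\[
T'=\lfloor(T-1)/m^2\rfloor,\qquad M_i'=\lfloor(M_i-1)/m^2\rfloor,
\]
so that $T'+1\geq T/m^2$ and $M_i'+1\geq M_i/m^2$. For $0\leq n\leq m$, let
$I_n$ be generated by the derivatives of $f$ with $s_j\leq nT'$ for all $j$
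and $\kappa_i\leq nM_i'$ for all $i$. Let $Z_n$ be its zero set. Then
$Z_0\supset\cdots\supset Z_m$, and $Z_m$ contains the $K$ given points.

If $Z$ is a component of $Z_n$ contained in $Z_{n+1}$, then
Lemma~\ref{lem:length}(ii) applies to $I_n$ and to any transverse family
chosen among the $\partial_j$ and the $E_i$. Each $\partial_j$ in the
family contributes a factor of at least $T/m^2$, and each $E_i$ a factor of
at least $M_i/m^2$.

If all $K$ points were isolated in $Z_{m-1}$, the two parts of
Lemma~\ref{lem:length} would give $KS\leq C_1$, contrary to (Z4). So at one
of the points the local dimensions of $Z_0,\ldots,Z_{m-1}$ all lie between
$1$ and $m-1$. Two consecutive ones coincide. We obtain an index $n$ and a
common component $Z$ of $Z_n$ and $Z_{n+1}$, of codimension $c$ with
$1\leq c<m$.

Write $\cN=\cN(Z)$. Let $\cN_\omega$ and $\cN_\theta$ be its intersections
with the span of the $\omega_j$ and with the span of the $\theta_i$. Denote
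their dimensions by $b$ and $e$, so that $b+e\leq c$. The common kernel of
the $\partial_j$ on $\cN$ is $\cN_\theta$, and that of the $E_i$ is
$\cN_\omega$. This gives two ways to form transverse families.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.7em]
\item Any $e$ fields $E_i$ inducing a basis of $\cN_\theta^*$ can be
completed by $c-e$ of the $\partial_j$.
\item Any $c-b$ fields $E_i$ inducing a basis of $(\cN/\cN_\omega)^*$ can
be completed by $b$ of the fields $\partial/\partial x$,
$\partial/\partial Y_j$.
\end{enumerate}
We use (a) to bound $\len(I_n,Z)$ from below. Since $E_i$ is a unit
multiple of $\partial/\partial X_i$, we can use (b) to bound it from above.

If $c>b+e$, this comparison gives
\[
T^{b+1}\leq C_1\max\{N,L\}^bD_1\cdots D_k,
\]
contrary to (Z1). Hence $\cN=\cN_\omega\oplus\cN_\theta$.

For a nonzero vector $\sum a_i\theta_i$, consider the first and the last
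index $i$ with $a_i\neq0$. Choose a basis of $\cN_\theta$, with first
indices $i_1,\ldots,i_e$ and last indices $j_1,\ldots,j_e$, for which
$\sum_\mu(j_\mu-i_\mu)$ is minimal. If two basis vectors had the same first
index or the same last index, subtracting a multiple of the shorter from
the longer would lower this sum. So the $i_\mu$ are distinct, as are the
$j_\mu$. By triangularity, each of the families $(E_{i_\mu})$ and
$(E_{j_\mu})$ induces a basis of
$\cN_\theta^*\simeq(\cN/\cN_\omega)^*$. Using the first in (a) and the
second in (b), we find
\[
\Bigl(\frac T{\max\{N,L\}}\Bigr)^b
\prod_{\mu=1}^e\frac{M_{i_\mu}}{D_{j_\mu}}\leq C_1.
\]
There are $b+e=c\geq1$ factors on the left. By (Z1) and (Z2), this is
possible only if $i_\mu=j_\mu$ for some $\mu$.

Thus some $\theta_i$ lies in $\cN$. Lemma~\ref{lem:residue} gives $b=r+1$,
and therefore $e<k$. Now use $(E_{j_\mu})$ in both (a) and (b). The result
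is
\[
T^{r+1}\prod_\mu M_{j_\mu}\leq C_1NL^r\prod_\mu D_{j_\mu},
\qquad\text{that is,}\qquad
S\prod_{i\notin\{j_1,\ldots,j_e\}}\frac{D_i}{M_i}\leq C_1.
\]
The last product is nonempty, and this contradicts (Z3).
\end{proof}

\section{Approximation at several heights}\label{sec:heights}

Throughout this section, $\xi$ is a Baker number with a representation
\eqref{eq:xi} in which
\begin{equation}\label{eq:normal}
\beta_1,\ldots,\beta_r\in\Zbar,\qquad
1,\beta_1,\ldots,\beta_r\text{ are linearly independent over }\Q.
\end{equation}
For a large real number $V$, put
\begin{equation}\label{eq:LambdaK}
\Lambda=\log\log V,\qquad K=\lceil\Lambda^{2r+3}\rceil.
\end{equation}
The determinant below gains a constant multiple of $V$ in each row. The
parameters are chosen so that every loss is $O(V/\Lambda)$ in each row.

\begin{theorem}[Several-height estimate]\label{thm:several}
Let $k\geq1$ and $B\geq1$, and let $V$ be sufficiently large in terms of
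$k$, $B$ and the representation of $\xi$. Suppose that
\begin{equation}\label{eq:window}
\frac V{(\log V)^2}\leq w_1<v_1\leq w_2<v_2\leq\cdots\leq w_k<v_k\leq V,
\end{equation}
and that the ratios $\nu_i=v_i/w_i$ satisfy
\begin{equation}\label{eq:ratios}
\nu_i\geq K^2\Lambda\quad(1\leq i\leq k),\qquad
\nu_1\cdots\nu_k\geq\Lambda(K\Lambda)^{r+k}\log V.
\end{equation}
Then there are no algebraic numbers $\zeta_1,\ldots,\zeta_k$ with
\begin{equation}\label{eq:approx}
\deg\zeta_i\leq B,\qquad h(\zeta_i)\leq Bw_i,\qquad
|\xi-\zeta_i|\leq Be^{-v_i}.
\end{equation}
\end{theorem}

\begin{proof}
Assume that such numbers exist. Implied constants will depend only on $k$,
$B$ and the representation of $\xi$. Let $F$ be the field generated by all
the $\alpha_j$, $\beta_j$ and $\zeta_i$. Then $[F:\Q]\ll1$. Since $\xi$ is
transcendental and only finitely many roots of unity have degree at most
$B$, no $\zeta_i$ is zero or a root of unity when $V$ is large.

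\subsubsection*{Choice of parameters}

Set
\[
T=\Bigl\lceil\frac V{\Lambda^2}\Bigr\rceil,\quad
P=\frac V{(\log V)^3},\quad
L=\Bigl\lceil\frac V{K\Lambda}\Bigr\rceil,\quad
D_i=\Bigl\lceil\frac V{K\Lambda w_i}\Bigr\rceil,\quad
M_i=\Bigl\lceil\frac V{v_i}\Bigr\rceil,
\]
and
\[
A=\lceil V\rceil^{r+1}\prod_{i=1}^k(2M_i),\qquad
N=\Bigl\lceil\frac{2A}{L^rD_1\cdots D_k}\Bigr\rceil,\qquad
Q=NL^rD_1\cdots D_k.
\]
From \eqref{eq:window} and \eqref{eq:ratios} we obtain
\begin{equation}\label{eq:DM}
\frac{D_i}{M_i}\asymp\frac{\nu_i}{K\Lambda}\geq K,\qquad
\frac{M_i}{D_j}\gg K\Lambda\quad(i<j),\qquad
M_i\leq D_i\leq(\log V)^2.
\end{equation}
Also $\nu_1\cdots\nu_k\leq V/w_1\leq(\log V)^2$, so the quotient defining
$N$ tends to infinity. Consequently,
\begin{equation}\label{eq:N}
N\asymp\frac{V(K\Lambda)^{r+k}}{\nu_1\cdots\nu_k}\ll\frac V{\Lambda\log V},
\qquad 2A\leq Q\ll A.
\end{equation}
The ratio \eqref{eq:S} therefore satisfies
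$S\asymp(T/V)^{r+1}\asymp\Lambda^{-2r-2}$, whence
\[
KS\asymp\Lambda,\qquad SD_i/M_i\gg\Lambda.
\]
The quotients $T/N$, $T/L$ and $T/(D_1\cdots D_k)$ also tend to infinity.
Thus (Z1)--(Z4) hold for large $V$.

Apply Lemma~\ref{lem:correction}, with these $P$ and $T$, to each of
$\beta_1,\ldots,\beta_r$. This gives a number $\varrho$, polynomials
$\varphi_j$ and series $g_j$. For $t=(t_1,\ldots,t_r)$, write
\[
\varphi(t)=\sum_{j=1}^r\varphi_j(t_j),\qquad g(t)=\prod_{j=1}^rg_j(t_j).
\]
Let $q$ be a positive integer with $q\beta_0\in\Zbar$,
$q\varphi\in\Zbar[t]$ and $\log q\ll\log V$. Since
$\log(T/P)\ll\Lambda$, we have
\begin{equation}\label{eq:costs}
T\log\varrho+T\log(2T/P)+N\log V+KL+P\sum_iD_i+K\sum_iD_iw_i
\ll\frac V\Lambda.
\end{equation}

\subsubsection*{A nonzero determinant}

For $0\leq a<K$, define a local parametrization $\Psi_a(\eta,t,u)$ of $G$,
where $u=(u_1,\ldots,u_k)$, by
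\begin{equation}\label{eq:Psi}
\begin{gathered}
x=a\beta_0+\varphi(t)+\eta,\qquad Y_j=\alpha_j^a(1+t_j),\\
X_i=\zeta_i^a\,g(t)e^\eta(1+u_i).
\end{gathered}
\end{equation}
The points $\Psi_a(0)$ are distinct, because $\zeta_1$ is not a root of
unity.

Form a matrix $\cM$ as follows. Its $Q$ columns are indexed by the
monomials $x^nY^bX^d$ with $0\leq n<N$, $0\leq b_j<L$ and $0\leq d_i<D_i$.
Its rows are indexed by the tuples $(a,s_0,s,\kappa)$ of nonnegative
integers with $a<K$, $s_0+|s|<T$ and $\kappa_i<M_i$. The corresponding
entry is
\begin{equation}\label{eq:entry}
\varrho^Tq^Ns_0!\,[\eta^{s_0}t^su^\kappa]\,(x^nY^bX^d)\circ\Psi_a.
\end{equation}

The columns are linearly independent. To see this, put
\[
z_0=\varphi(t)+\eta,\qquad z_j=\log(1+t_j),\qquad z_i'=\log(1+u_i).
\]
In these local coordinates, $\Psi_a$ carries $\partial/\partial z_j$ to
$\partial_j$ for $0\leq j\leq r$, and $\partial/\partial z_i'$ to $E_i$.
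Moreover, there is an equality of ideals
\[
(\eta,t_1,\ldots,t_r)^T+\sum_i(u_i)^{M_i}
=(z_0,\ldots,z_r)^T+\sum_i(z_i')^{M_i}.
\]
A relation among the columns is a polynomial $f$ such that every
$f\circ\Psi_a$ lies in this ideal. Lemma~\ref{lem:zero} then gives $f=0$.

We may therefore fix a nonzero $Q\times Q$ minor $\Delta$ of $\cM$. It lies
in the number field $F'$ generated over $F$ by $\varrho$ and the
coefficients of $\varphi$. No bound for $[F':F]$ will be needed.

\subsubsection*{Bounds at all places}

The entry \eqref{eq:entry} equals
\[
\gamma\prod_j\alpha_j^{ab_j}\prod_i\zeta_i^{ad_i},
\]
where
\[
\gamma=\varrho^Tq^N\prod_i\binom{d_i}{\kappa_i}\cdot
s_0!\,[\eta^{s_0}t^s]\Bigl\{(a\beta_0+\varphi(t)+\eta)^n
(1+t)^b\bigl(g(t)e^\eta\bigr)^{|d|}\Bigr\}.
\]
The operation $s_0!\,[\eta^{s_0}]$ is differentiation at $\eta=0$, and it
introduces no denominator. Hence $\gamma\in\Zbar$, by
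Lemma~\ref{lem:correction}(iii) and the choice of $q$.

To bound the conjugates of $\gamma$, use Cauchy's inequality on the
polydisc
\begin{equation}\label{eq:polydisc}
|\eta|\leq P,\qquad |t_j|\leq\tfrac12.
\end{equation}
There, by Lemma~\ref{lem:correction}(ii), every conjugate of the expression
in braces has modulus at most
$\exp O(N\log V+L+P\sum_iD_i)$. Extracting the coefficient costs a factor
\begin{equation}\label{eq:cauchy}
s_0!\,P^{-s_0}2^{|s|}\leq(2T/P)^T.
\end{equation}
By \eqref{eq:costs}, we conclude that $\house\gamma\leq e^{O(V/\Lambda)}$.

For a place $v$ of $F'$, let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value of $\Q$, and put
\[
H_v=KL\sum_j\log^+|\alpha_j|_v+K\sum_iD_i\log^+|\zeta_i|_v.
\]
Since $\log Q\ll\log V$, expanding the determinant gives
\begin{equation}\label{eq:allplaces}
\frac{\log|\Delta|_v}Q\leq
\begin{cases}
H_v,&v\text{ finite},\\
H_v+O(V/\Lambda),&v\text{ archimedean}.
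\end{cases}
\end{equation}
By \eqref{eq:approx} and \eqref{eq:costs},
\begin{equation}\label{eq:heightsum}
\sum_v\frac{[F'_v:\Q_v]}{[F':\Q]}H_v
=KL\sum_jh(\alpha_j)+K\sum_iD_ih(\zeta_i)\ll\frac V\Lambda.
\end{equation}

\subsubsection*{The embeddings that fix the approximations}

Let $\sigma:F'\to\C$ be an embedding that is the identity on $F$. We claim
that
\begin{equation}\label{eq:good}
\frac{\log|\sigma\Delta|}Q\leq-\frac V2+O\Bigl(\frac V\Lambda\Bigr).
\end{equation}
We prove this by showing that $\sigma\cM$ is very close to a matrix of rank
at most $A$.

To the column $(n,b,d)$ attach the entire function
\[
f(x,y)=x^n\exp\Bigl(\sum_{j=1}^rb_jy_j
+|d|\Bigl(x+\sum_{j=1}^r\beta_jy_j\Bigr)\Bigr)
\]
on $\C^{r+1}$. To the row $(a,s_0,s,\kappa)$ attach the numbers
$\tau_i=(\zeta_i/\xi)^a$ and the linear functional
\[
\Phi(f)=(\sigma\varrho)^Tq^Ns_0!\,[\eta^{s_0}t^s]\,
f\Bigl(a\beta_0+(\sigma\varphi)(t)+\eta,\
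\bigl(a\lambda_j+\log(1+t_j)\bigr)_j\Bigr).
\]
Under the substitution in this formula, $\exp(x+\sum\beta_jy_j)$ becomes
$\xi^a(\sigma g)(t)e^\eta$. The entry of $\sigma\cM$ is therefore
\begin{equation}\label{eq:factor}
\Phi(f)\prod_{i=1}^kU_i,\qquad
U_i=[u_i^{\kappa_i}]\bigl(\tau_i(1+u_i)\bigr)^{d_i}.
\end{equation}

The same substitution maps the polydisc \eqref{eq:polydisc} into a polydisc
\[
\mathcal D=\{|x|\leq CP,\ |y_j|\leq CK\},\qquad C\ll1,
\]
which is independent of the row. By \eqref{eq:cauchy} and
\eqref{eq:costs}, the functional $\Phi$ has norm at most
$e^{O(V/\Lambda)}$ for the supremum norm on $\mathcal D$. On the polydisc
with radii $e$ times as large,
\[
\log|f|\leq O\Bigl(N\log V+KL+P\sum_iD_i\Bigr)=O(V/\Lambda).
\]
Let $f^*$ be the part of the Taylor series of $f$ at the origin in which
all partial degrees are less than $\lceil V\rceil$. Cauchy's inequality
gives
\begin{equation}\label{eq:ftail}
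|\Phi(f^*)|\leq e^{O(V/\Lambda)},\qquad
|\Phi(f)-\Phi(f^*)|\leq e^{-V+O(V/\Lambda)}.
\end{equation}

Next, write $\tau_i(1+u_i)=1+(\tau_i-1+\tau_iu_i)$ and expand:
\begin{equation}\label{eq:Ui}
U_i=\sum_{l\geq\kappa_i}\binom{d_i}l\cdot
\binom l{\kappa_i}\tau_i^{\kappa_i}(\tau_i-1)^{l-\kappa_i}.
\end{equation}
Let $U_i^*$ be the sum of the terms with $l<2M_i$. By \eqref{eq:approx} and
\eqref{eq:window}, we have $|\tau_i-1|\ll Ke^{-v_i}$, and so
$|\tau_i-1|\leq1$. In the omitted terms, $l-\kappa_i\geq M_i$. Since
$M_iv_i\geq V$, it follows from \eqref{eq:DM} that
\begin{equation}\label{eq:Utail}
|U_i^*|\leq4^{D_i},\qquad
|U_i-U_i^*|\leq4^{D_i}|\tau_i-1|^{M_i}\leq e^{-V+O(V/\Lambda)}.
\end{equation}

Let $\cM_0$ be the matrix with entries $\Phi(f^*)\prod_iU_i^*$. Expand
$f^*$ into monomials and each $U_i^*$ as in \eqref{eq:Ui}, inserting zero
terms for $l<\kappa_i$. This writes every entry as a sum over one and the
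same set of $\lceil V\rceil^{r+1}\prod_i(2M_i)=A$ indices. Each summand is
a function of the row multiplied by a function of the column. Thus $\cM_0$
has rank at most $A$.

By \eqref{eq:ftail} and \eqref{eq:Utail}, the entries of $\cM_0$ have
modulus at most $e^{O(V/\Lambda)}$, and those of
$\cM_1=\sigma\cM-\cM_0$ have modulus at most $e^{-V+O(V/\Lambda)}$. Expand
$\sigma\Delta$ by multilinearity into $2^Q$ determinants, each row of which
comes from $\cM_0$ or from $\cM_1$. Those with more than $A$ rows from
$\cM_0$ vanish. The others have at least $Q-A\geq Q/2$ rows from $\cM_1$.
Hence
\[
|\sigma\Delta|\leq2^QQ!\,\exp\bigl(-QV/2+O(QV/\Lambda)\bigr),
\]
which proves \eqref{eq:good}.

\subsubsection*{The product formula}

The embeddings that are the identity on $F$ form a proportion $1/[F:\Q]$ of
all embeddings of $F'$ into $\C$. Apply the product formula to
$\Delta\neq0$, using \eqref{eq:good} for these embeddings and
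\eqref{eq:allplaces} everywhere else. With \eqref{eq:heightsum}, this gives
\[
0\leq-\frac V{2[F:\Q]}+O\Bigl(\frac V\Lambda\Bigr).
\]
Since $[F:\Q]\ll1$, this is false for large $V$.
\end{proof}

\section{From several heights to algebraic independence}\label{sec:deduction}

\subsection{Proof of Theorem~\ref{thm:chain}}

We first reduce to \eqref{eq:normal}. Choose algebraic integers
$\beta_1',\ldots,\beta_{r'}'$ which, together with $1$, form a basis of the
$\Q$-span of $1,\beta_1,\ldots,\beta_r$. Expressing the $\beta_j$ in this
basis gives
\[
\xi=e^{\lambda_0'}\exp(\beta_0+\beta_1'\lambda_1'+\cdots
+\beta_{r'}'\lambda_{r'}'),
\]
where each $\lambda_l'$ is a rational linear combination of the
$\lambda_j$. Thus each $e^{\lambda_l'}$ is algebraic. After dividing $\xi$
and the $\zeta_i$ by $e^{\lambda_0'}$ and enlarging $B$, we may assume
\eqref{eq:normal}.

Put
\[
c=2+(2r+4)(r+k)+(4r+7)k,\qquad V=w_1(\log w_1)(\log\log w_1)^c,
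\]
and define $\Lambda$ and $K$ by \eqref{eq:LambdaK}. Suppose that $w_1$ is
large and that $w_{k+1}>V$. For each $i\leq k$ with $w_i<V$, set
$v_i=\min\{w_{i+1},V\}$ and $\nu_i=v_i/w_i$. The product of these ratios is
\[
\frac V{w_1}=(1+o(1))\Lambda^c\log V\leq(\log V)^2.
\]
Discard the indices for which $\nu_i<K^2\Lambda$. Since
$K^2\Lambda\sim\Lambda^{4r+7}$ and $K\Lambda\sim\Lambda^{2r+4}$, the
product of the remaining ratios is at least
\[
(1+o(1))\Lambda^{c-(4r+7)k}\log V\geq\Lambda(K\Lambda)^{r+k}\log V.
\]
In particular, some indices remain. The corresponding data satisfy
\eqref{eq:window}, \eqref{eq:ratios} and \eqref{eq:approx}, with $k$
replaced by their number. This contradicts Theorem~\ref{thm:several}.
\qed

\subsection{Proof of Corollary~\ref{cor:field}}

We begin with a consequence of Theorem~\ref{thm:chain}. Let $(w_n)$ be
strictly increasing and unbounded. Suppose that a Baker number $\xi$ has
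approximations $\zeta_n$ of bounded degree with $h(\zeta_n)\ll w_n$ and
$|\xi-\zeta_n|\ll e^{-w_{n+1}}$. Then, for each fixed $k$ and all large
$n$,
\begin{equation}\label{eq:step}
w_{n+k}\leq w_n(\log w_n)^2.
\end{equation}
The case $k=1$ shows that $\sqrt{\log w_{n+1}}-\sqrt{\log w_n}\to0$. Hence
$\log w_n\leq n^2$ for large $n$. For each fixed $k$ and all large $n$, we
therefore have
\begin{equation}\label{eq:stepn}
w_{n+k}\leq n^4w_n.
\end{equation}

Now suppose that a Baker number $\xi$ is algebraic over $\mathbb K$. It is
then algebraic over $\Q(\vartheta)$, where
$\vartheta=(\vartheta_1,\ldots,\vartheta_s)$ is a finite tuple of the given
generators. Clearing denominators in its minimal polynomial gives
$R\in\Z[z_1,\ldots,z_s,X]$ with
\[
R(\vartheta,\xi)=0,\qquad
\frac{\partial R}{\partial X}(\vartheta,\xi)\neq0.
\]
Let $\vartheta^{(n)}$ be the tuple of $n$th partial sums. Its entries lie
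in a fixed number field and have height $O(u_n)$. For some $c_0>0$, we also
have $|\vartheta-\vartheta^{(n)}|\ll e^{-c_0u_{n+1}}$.

By the implicit function theorem, for large $n$ the polynomial
$R(\vartheta^{(n)},X)$ has a simple root $\zeta_n$ with
$|\xi-\zeta_n|\ll e^{-c_0u_{n+1}}$. This polynomial is nonzero and of
bounded degree, and its coefficients lie in a fixed number field and have
height $O(u_n)$. So $\zeta_n$ has bounded degree and $h(\zeta_n)\ll u_n$.
Applying \eqref{eq:stepn} with $w_n=c_0u_n$, we obtain
\[
n^{k\eps}\leq\frac{u_{n+k}}{u_n}\leq n^4
\]
for all large $n$. This is impossible when $k>4/\eps$.
\qed

\subsection{Proof of Theorem~\ref{thm:liouville}}

Take $u_n=n!$ in Corollary~\ref{cor:field}. Then $\ell\in\mathbb K$, so
every Baker number is transcendental over $\Q(\ell)$. Since $\ell$ is
transcendental by Liouville's theorem, the first assertion follows.

Let $\beta\neq0$ be algebraic and put $\lambda=\beta\log\ell$, for any
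determination of the logarithm. If $\ell^\beta=e^\lambda$ were algebraic,
then $\ell=\exp(\beta^{-1}\lambda)$ would be a Baker number. This
contradicts the first assertion.
\qed

\subsection{Proof of Corollary~\ref{cor:digits}}

The convergents satisfy $|\xi-p_n/q_n|\leq1/q_{n+1}$, so \eqref{eq:stepn}
holds with $w_n=\log q_n$. Iterating it gives
\[
\log\log q_n\leq\frac4k\,n\log n+O_k(1).
\]

Next, let $u_1<u_2<\cdots$ be the positions of the nonzero digits after the
point in base $b$. The truncation of $\xi$ at position $u_j$ has height
$O(u_j)$ and differs from $\xi$ by at most $b^{1-u_{j+1}}$. Thus
\eqref{eq:step} holds with $w_j=u_j\log b$. For large $j$ with $u_j\leq n$,
it gives $\log u_{j+k}-\log u_j\leq2\log\log n+O(1)$. Consequently,
\[
Z(n)\geq\Bigl(\frac k2+o(1)\Bigr)\frac{\log n}{\log\log n}.
\]
Both assertions follow, since $k$ is arbitrary.
\qed

\end{document}
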